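\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\p}{\partial}
\newcommand{\wL}{\widetilde{L}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
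\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Simple Lie algebras of vector fields]{Simple Lie algebras with a subalgebra of finite codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Simple Lie algebras, Lie algebras of Cartan type, superelliptic Lie algebras, Krichever--Novikov algebras, differentially simple rings, isomorphism problem, bracket width}

\begin{document}

\begin{abstract}
We classify the infinite dimensional simple complex Lie algebras that have a proper subalgebra of finite codimension. This class contains every infinite dimensional simple Lie algebra of algebraic, holomorphic or formal vector fields. We prove that each such algebra is of Cartan type W, S, H or K over a differentially simple commutative algebra $R$. No grading, growth or finite generation hypothesis is made. The algebra $R$ and its geometric structure are determined by the Lie algebra. As an application, all these Lie algebras have finite bracket width.
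\end{abstract}
\maketitle

\section{Introduction}

The ground field is $\C$. Commutative algebras are associative and have a unit, and $L^{(2)}$ denotes the second derived algebra of a Lie algebra $L$.

In \cite{CGLZ} Cox, Guo, Lu and Zhao determined when the Lie algebra of derivations of a superelliptic curve $u^m=P(t)$ is simple, and studied isomorphisms between such algebras. Their simplicity criterion rests on a theorem of Jordan \cite{J1,J2}: a nonzero Lie subalgebra and $R$-submodule $\cT$ of $\Der(R)$ is a simple Lie algebra if $R$ has no $\cT$-stable ideals except $0$ and $R$. Many other simple Lie algebras of derivations are not modules over a ring of functions. Examples are the algebras of Block \cite{Bl} and the generalized divergence free and Hamiltonian algebras, see for instance \cite{DZ,Xu}. Behind all these constructions lies one question: what are \emph{all} the simple Lie algebras of vector fields?

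The question has an intrinsic form. The fields vanishing at a point form a subalgebra of finite codimension, and conversely a proper subalgebra of finite codimension realizes a simple Lie algebra by formal vector fields \cite{GS}. The local answer is Cartan's theorem \cite{Ca,GQS,Gu}: in the infinite dimensional case the \emph{completion} is one of $W_n$, $S_n$, $H_n$, $K_n$. But the completion forgets almost everything. For example, all Krichever--Novikov algebras, of every genus, have completion $W_1$. Mathieu \cite{Ma} classified the simple $\Z$-graded Lie algebras of finite growth, but the algebras attached to curves of positive genus are not among them. Without a grading, the closest earlier work known to us is that of Razmyslov. He described the simple Lie algebras satisfying the standard identity of degree five \cite{R1}, which covers the completion $W_1$. He also found polynomials in the adjoint operators of $W_n$ that act as multiplication by functions \cite{R2}. That method cannot be applied to $S_n$ and $H_n$, which are not stable under multiplication by functions.

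In this paper we answer the question. Our main result, Theorem~\ref{main}, is the following.

\smallskip
\emph{An infinite dimensional Lie algebra is simple and has a proper subalgebra of finite codimension if and only if it is a Lie algebra of Cartan type \textup{W}, \textup{S}, \textup{H} or \textup{K} over a differentially simple commutative algebra having a point.}
\smallskip

\noindent This is a converse to Jordan's theorem. It is also a characteristic zero counterpart of the structural characterization of the modular Lie algebras of Cartan type \cite{Wi}. The constructions in the list are not new, and simplicity and isomorphism theorems for algebras of this kind go back to Grabowski \cite{Gr}, Jordan \cite{J1,J2} and Skryabin \cite{S1,S2}. The new assertion is that the list is complete. We regard the case of type W as essentially due to Razmyslov. The work lies in the other three types.

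In the second section we define the Lie algebras of Cartan type and compare them with their formal models.

In the third section we start from an arbitrary dense subalgebra $L$ of $W_n$, $S_n$, $H_n$ or $K_n$ and produce functions from it. They are traces of operators that act on a high tensor power of $L$ and are built from brackets and alternation. Luna's criterion for closed orbits shows that these traces do not vanish.

In the fourth section we descend from the tensor power to $L$. Theorem~\ref{dense} says that every dense subalgebra, simple or not, contains a nonzero ideal which is the image of a module over a ring of functions under a standard differential operator. For vector fields on curves, results of this kind were obtained by Bell and Buzaglo \cite{BB} and by Buzaglo and Ingalls \cite{BI}.

The fifth section contains the classification. We deduce in Corollary~\ref{width} that every simple Lie algebra of vector fields has finite bracket width. This invariant was studied in \cite{DKR}, and its finiteness for the algebra of all vector fields on a smooth affine variety is due to Andrist and Regeta \cite{AR}.

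The last section treats the isomorphism problem. By Theorem~\ref{iso}, every isomorphism between the Lie algebras in our list comes from an isomorphism of the underlying geometric data.

\section{Lie algebras of Cartan type}

Let $R$ be a commutative algebra. A \emph{point} of $R$ is an algebra homomorphism $R\to\C$. A \emph{foliation of rank $n\ge1$} on $R$ is a Lie subalgebra $\cT\subseteq\Der(R)$ which is a finitely generated projective $R$-submodule of rank $n$, such that the forms $df:\xi\mapsto\xi(f)$, $f\in R$, generate $\Hom_R(\cT,R)$. If $L$ is a set of derivations, we call $R$ \emph{$L$-simple} when its only $L$-stable ideals are $0$ and $R$.

An action of a Lie algebra of derivations on an $R$-module is \emph{compatible} if $\xi\cdot(fu)=\xi(f)u+f\,\xi\cdot u$. A \emph{flat line bundle} is an invertible $R$-module $M$ with a compatible action of $\cT$ which is $R$-linear in $\xi\in\cT$. The usual formulas define the exterior and Lie derivatives of $M$-valued forms on $\cT$.

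A \emph{Cartan datum} $\cD$ consists of a commutative algebra $R$ having a point, a foliation $\cT$ of rank $n$ such that $R$ is $\cT$-simple, and one of the following structures.
\begin{itemize}
\item[(W)] No further structure.
\item[(S)] Here $n\ge3$. A flat line bundle $M$ and an isomorphism of $R$-modules $\omega:\Lambda^n\cT\to M$.
\item[(H)] Here $n=2m\ge2$. A flat line bundle $M$ and a closed form $\omega:\Lambda^2\cT\to M$ inducing an isomorphism $\cT\to\Hom_R(\cT,M)$.
\item[(K)] Here $n=2m+1\ge3$. A submodule $\cC\subset\cT$ such that $M=\cT/\cC$ is invertible and the bracket induces an isomorphism $\cC\to\Hom_R(\cC,M)$.
\end{itemize}
Let $\wL(\cD)$ consist of the $\xi\in\cT$ that preserve the structure: the Lie derivative of $\omega$ along $\xi$ is zero in types S and H, and $[\xi,\cC]\subseteq\cC$ in type K. The \emph{Lie algebra of Cartan type} attached to $\cD$ is
$$L(\cD)=\wL(\cD)^{(2)}.$$

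\noindent{\bf Example 1.} If $R$ is the coordinate ring of a smooth irreducible affine variety, then $\cT=\Der(R)$ gives a datum of type W. The simple superelliptic Lie algebras arise in this way. The rank can also be smaller than the dimension: take $R=\C[x^{\pm1},y^{\pm1}]$ and $\cT=R(x\p_x+\sqrt2\,y\p_y)$.

\smallskip
\noindent{\bf Example 2.} Let $R=\C[x^{\pm1},y^{\pm1}]$, $\cT=\Der(R)$ and $\gamma=(a,b)\in\C^2\setminus\Z^2$. Put $M=Rx^ay^b$ and $\omega=x^{a-1}y^{b-1}dx\wedge dy$. This datum of type H gives the Block algebra with basis $e_\alpha$, $\alpha\in\gamma+\Z^2$, and brackets $[e_\alpha,e_\beta]=\det(\alpha,\beta)e_{\alpha+\beta-\gamma}$. The flat line bundle $M$ is not trivial.

\smallskip
Next we fix notation for the formal models. Let $\cO=\C[[x_1,\dots,x_n]]$, let $F$ be its field of fractions, and put
$$W_n=\bigoplus_i\cO\p_i\ \subset\ T=\bigoplus_iF\p_i.$$
For $n\ge3$ the algebra $S_n$ consists of the fields preserving $\omega=dx_1\wedge\dots\wedge dx_n$. In types H and K we call the coordinates $p_i,q_i$ ($1\le i\le m$) and, in type K, $t$. Put
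$$H_f=\sum_i(f_{p_i}\p_{q_i}-f_{q_i}\p_{p_i}),\qquad E=\sum_i(p_i\p_{p_i}+q_i\p_{q_i}).$$
The Hamiltonian algebra $H_n$ preserves $\omega=\sum dp_i\wedge dq_i$. It consists of the fields $X_f=H_f$, $f\in\cO$. We have $\omega(X_f,\zeta)=-\zeta(f)$ and $[\xi,\eta]=X_{\omega(\xi,\eta)}$ for Hamiltonian $\xi,\eta$, and we put $\{f,g\}=X_f(g)$.

The contact algebra $K_n$ preserves the kernel of $\theta=dt+\frac12\sum(p_idq_i-q_idp_i)$. It consists of the fields
$$X_f=f\p_t+Z_{df},\qquad Z_{df}=H_f+\tfrac12f_tE-\tfrac12E(f)\p_t .$$
Here $\pi\mapsto Z_\pi$ is an $F$-linear map $T^*\to\ker\theta$ with kernel $F\theta$. We have $\theta(X_f)=f$ and $\Div X_f=(m+1)f_t$, and we put $\{f,g\}=X_f(g)-f_tg$. In both types $[X_f,X_g]=X_{\{f,g\}}$.

From now on $\cP$ is one of $W_n,S_n,H_n,K_n$, with the power series topology. It has no closed ideals except $0$ and $\cP$, and the fields vanishing at the origin form a maximal subalgebra. We define an $\cO$-module $\widehat N$ and a map $\delta:\widehat N\to\cP$ by the following table, whose last column is explained below.
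\begin{equation}\label{table}
\begin{array}{c|c|l|c}
 &\widehat N&\qquad\delta&N\\ \hline
\mathrm W&W_n&\delta(\zeta)=\zeta&\cT\\
\mathrm S&\Lambda^2_{\cO}W_n&\delta(\xi\wedge\eta)=[\xi,\eta]+\Div(\xi)\eta-\Div(\eta)\xi&\Lambda^2\cT\\
\mathrm H&W_n&\delta(\zeta)=X_{\Div\zeta}&M\cT\\
\mathrm K&\cO&\delta(g)=X_g&M
\end{array}
\end{equation}
The algebra $\cP$ acts compatibly on $\widehat N$, by Lie derivatives in the first three types and by $X_f\cdot g=\{f,g\}$ in type K. The map $\delta$ is a surjective $\cP$-equivariant differential operator of order at most $2$. It extends to $F\otimes_{\cO}\widehat N$. For $\nu\ne0$ the operator $g\mapsto\delta(g\nu)$ is nonzero, as its principal symbol shows.

A Cartan datum is \emph{embedded} if $R\subseteq\cO$, $\cT\subseteq W_n$, $\cO\cT=W_n$, and its structure is the restriction of the standard one. Then $M\subseteq\cO$ is the module of values of $\omega$ or $\theta$ on $\cT$, and we define the $R$-submodule $N\subseteq\widehat N$ by \eqref{table}.

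\begin{lemma}\label{embed} Let $\cD$ be a Cartan datum and $\wL=\wL(\cD)$.
\begin{itemize}
\item[(a).] For each point $\varepsilon$ of $R$, the datum $\cD$ is isomorphic to an embedded one in which $\varepsilon$ is evaluation at the origin.
\item[(b).] If $\cD$ is embedded, then $\wL=\cT\cap\cP$, $R\wL=\cT$ and
$$L(\cD)\subseteq\delta(N)\subseteq\wL .$$
Moreover $L(\cD)$ and all its nonzero ideals are dense in $\cP$.
\end{itemize}
\end{lemma}

\begin{proof}
(a). After inverting an element on which $\varepsilon$ does not vanish, the dual of $\cT$ has a basis $df_1,\dots,df_n$ with $f_i\in\ker\varepsilon$. The dual basis $D_1,\dots,D_n$ commutes, because $[D_i,D_j]$ kills all the $f_k$. The Taylor homomorphism $g\mapsto\sum_\alpha\varepsilon(D^\alpha g)x^\alpha/\alpha!$ from $R$ to $\cO$ has a $\cT$-stable kernel, so it is injective. It carries $f_i$ to $x_i$ and $D_i$ to $\p_i$. In types S and H the same formula, with values in $M/(\ker\varepsilon)M\simeq\C$, embeds $M$ in $\cO$ compatibly with $R$ and $\cT$. The structure thus becomes a formal volume form, symplectic form or contact distribution. A formal change of coordinates makes it standard.

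(b). The equality $\wL=\cT\cap\cP$ holds because $\cT$ generates $W_n$. The other formulas are clear in type W.

In type S we have $\Div\cT\subseteq R$, so $\delta(N)\subseteq\wL$. Also $[\xi,\eta]=\delta(\xi\wedge\eta)$ for $\xi,\eta\in\wL$. The fields $\delta(g\xi\wedge\eta)-g\delta(\xi\wedge\eta)=\xi(g)\eta-\eta(g)\xi$, with $g\in R$ and $\xi,\eta\in\cT$, generate $\cT$.

In type H nondegeneracy gives $X_u\in\cT$ for $u\in M$, and it shows that the fields $X_{gu}-gX_u=uX_g$ generate $\cT$. Hence $N$ is spanned by the $vX_u$ with $u,v\in M$. Since $\delta(vX_u)=[X_u,X_v]$, we get $\delta(N)=[X_M,X_M]$. Finally $[\wL,\wL]\subseteq X_M\subseteq\wL$.

In type K let $u=\theta(\zeta)$ with $\zeta\in\cT$. The map $\eta\mapsto\theta([\zeta,\eta])$ is $R$-linear on $\cC$, so there is $\zeta'\in\cC$ such that $\zeta-\zeta'$ preserves $\cC$. Thus $X_u=\zeta-\zeta'\in\cT$, and $\wL=\delta(N)$. The fields $X_{gu}-gX_u=uZ_{dg}$ generate $\cC$, so $R\wL=\cT$.

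The algebra $R$ contains a system of coordinates at the origin, so it is dense in $\cO$. Hence $N$ is dense in $\widehat N$ and $\wL$ is dense in $\cP$. A nonzero ideal of a dense subalgebra is again dense, because its closure is an ideal of $\cP$. Applying this repeatedly gives the last assertion.
\end{proof}

We will often use the following remark.

\begin{lemma}\label{compare}
Let $R$ be an $L$-simple domain with field of fractions $Q$, where $L$ is a Lie algebra of derivations. Let $U,U'$ be $L$-stable $R$-submodules of a $Q$-vector space with a compatible action of $L$. If $U$ is finitely generated and $U\subseteq QU'$, then $U\subseteq U'$.
\end{lemma}

\begin{proof} The ideal $\{f\in R\mid fU\subseteq U'\}$ is nonzero and $L$-stable. \end{proof}

\section{Functions attached to a dense subalgebra}

In this section and the next, $L$ is an arbitrary dense subalgebra of $\cP$.

\subsection{Expansion at the generic point}
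Give the affine space its additive group structure in types W, S, H. In type K give it the Heisenberg group structure for which $\theta$ is left invariant. Let $\cP_F$ be the Lie algebra over $F$ defined in the same way as $\cP$, in new variables $u_1,\dots,u_n$. Pulling a vector field back by the translation $u\mapsto x\cdot u$ defines a homomorphism of Lie algebras over $\C$,
$$j:\cP\to\cP_F .$$
The coefficients of $j\xi$ lie in $\cO$, and setting $x=0$ gives back $\xi$. Since $L$ is dense, Nakayama's lemma gives
\begin{equation}\label{jets}
\text{$j(L)$ spans, over $F$, each space of finite jets of $\cP_F$ at $u=0$.}
\end{equation}
The value of $j\xi$ at $u=0$ is the vector of coordinates of $\xi$ in the left invariant frame. We therefore identify the space of values at $u=0$ with $T$, so that $(j\xi)(0)=\xi$.

Let $Q\supseteq\C$ be an $L$-stable subfield of $F$. The space $Q\otimes L$ is a Lie algebra under
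$$[a\otimes\xi,b\otimes\eta]=ab\otimes[\xi,\eta]+a\xi(b)\otimes\eta-b\eta(a)\otimes\xi .$$
The kernel $\fh_Q$ of the multiplication map $Q\otimes L\to T$ is a Lie algebra over $Q$. It acts $Q$-linearly on every $Q$-vector space with a compatible action of $L$, and it preserves the $L$-stable $Q$-subspaces. By \eqref{jets}, the image of $\fh_F$ in $\End_F(T)$ is the linear isotropy algebra $\fg$ of $\cP_F$. This is $\mathfrak{gl}(T)$, $\mathfrak{sl}(T)$ or $\mathfrak{sp}(T)$ in the first three types. In type K, the only proper nonzero $\fg$-stable subspace of $T$ is $\ker\theta=[\fg,\fg]T$.

\begin{lemma}\label{forms}
\begin{itemize}
\item[(a).] An $L$-stable subspace $U\subseteq\cO$ with $U\not\subseteq\C$ contains elements $f_1,\dots,f_n$ whose differentials form a basis of $T^*$.
\item[(b).] Let $R\ne\C$ be an $L$-stable subalgebra of $\cO$ with field of fractions $Q$. Then $T_Q=QL$ is a $Q$-form of $T$, and the image of $\fh_Q$ in $\End_Q(T_Q)$ is a $Q$-form of $\fg$.
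\item[(c).] In types \textup H and \textup K the values of $\omega$, respectively $\theta$, on $T_Q$ form a one dimensional $Q$-subspace $M_Q\subseteq F$. In all types, the space $N_Q$ defined from $T_Q$ and $M_Q$ by \eqref{table} has no proper nonzero $L$-stable $Q$-subspace.
\end{itemize}
\end{lemma}

\begin{proof}
(a). The fields that kill $U$ form a proper $L$-stable $F$-subspace of $T$. It is stable under $\fg$ and closed under brackets, so it is zero.

(b). Take $f_i\in R$ as in (a). The fields $\zeta$ with all $\zeta(f_i)\in Q$ constitute a $Q$-form of $T$. It contains $L$, and $FL=T$, so it equals $QL$. It follows that $F\otimes_Q\fh_Q=\fh_F$.

(c). By (b), the line of $\fg$-invariant skew forms in type H, and the hyperplane $[\fg,\fg]T$ in type K, are defined over $Q$. The last statement holds because $F\otimes_QN_Q$ is an irreducible $\fg$-module.
\end{proof}

Taking commutators with the functions $f_i$ reduces any nonzero differential operator with coefficients in $F$ to a nonzero operator of order zero. In particular, such an operator cannot vanish on a nonzero ideal of $R$.

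\begin{lemma}\label{nonconst}
Let $r:\cP^{\otimes d}\to\cO$, $d\ge1$, be a nonzero $\cP$-equivariant multilinear differential operator. Then $r(L^{\otimes d})$ is $L$-stable and is not contained in $\C$.
\end{lemma}

\begin{proof}
Stability is clear. If $r$ takes constant values on $L$, then by continuity it does so on $\cP$. It is then an invariant multilinear form which depends only on finite jets at the origin. So $\{\xi\mid r(\xi\otimes\cP^{\otimes(d-1)})=0\}$ is a nonzero closed ideal of $\cP$, and $r=0$.
\end{proof}

\subsection{Type W}
We filter vector fields by $\ord$, the lowest degree of a term when $x^\alpha\p_i$ is given degree $|\alpha|-1$. The same applies to $\cP_F$, using the variables $u_i$. Tensor and exterior powers carry the induced filtrations.

We use the following theorem of Razmyslov \cite[Theorem 12.1]{R2}. If $\mathfrak s$ is a finite dimensional simple Lie algebra, there is a multilinear associative polynomial with these properties: its variables are divided into groups of size $\dim\mathfrak s$, it is alternating in each group, and it acts as a nonzero scalar in the adjoint representation when a basis of $\mathfrak s$ is substituted for each group. The idea of applying this to $W_n$ is also his.

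\begin{lemma}\label{typeW}
If $\cP=W_n$, then $R=\{f\in\cO\mid fL\subseteq L\}$ is an $L$-stable algebra different from $\C$.
\end{lemma}

\begin{proof}
Take Razmyslov's polynomial $c$ for the algebra $\mathfrak{sl}_{n+1}\subset W_n$ of projective vector fields. An exterior product of $n^2+2n$ elements of $\cP_F$ has order at least $-n+0+n=0$. So for every family $y$ of elements of $\cP$, the operator $c(\ad jy)$ preserves the filtration of $\cP_F$. It induces an $F$-linear endomorphism $C(y)$ of $T$, which agrees with $c(\ad y)$ on $\cP$. The operator $r(y)=\tr C(y)$ is equivariant, and it is nonzero at the origin on bases of $\mathfrak{sl}_{n+1}$.

Let $\cA$ be the algebra of $\cO$-linear endomorphisms of $W_n$ preserving $L$. It contains $C(y)$ for $y$ in $L$, and it is stable under Lie derivatives along $L$. Hence $F\cA$ is a unital subalgebra of $\End_F(T)$ stable under $\ad\mathfrak{gl}(T)$, so it is $F$ or $\End_F(T)$. In both cases $\cA$ is a prime ring with a polynomial identity, and its center is $R$. Such a ring is finite dimensional over its center when the center is a field \cite{Ro}.

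Thus $R=\C$ would give $\dim\cA<\infty$. Then $\cP$ would act on $\cA$ by continuity, necessarily trivially, and all elements of $\cA$ would have constant trace. This contradicts Lemma~\ref{nonconst}.
\end{proof}

\subsection{Types S, H and K}
We need a second filtration $\wt$. In types S and H put $\wt=\ord$, and fix a topological basis of $\cP$ consisting of homogeneous fields.

In type K give $p_i,q_i$ the weight $2$ and $t$ the weight $3$, and let $\wt$ be the lowest weight of a term of a vector field. (The usual contact weights would not work below.) Use the basis $X_f$, where $f=t^iv^\alpha$ is a monomial and $v=(p,q)$. For both filtrations the leading term of $X_f$ is $H_f$ if $\alpha\ne0$, and $X_f$ itself if $\alpha=0$. These leading terms are linearly independent, so the basis is adapted to both filtrations. Writing $v^k$ for any monomial of degree $k$ in $v$, we have
\begin{equation}\label{weights}
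\begin{array}{c|cccccc}
f&1&v&v^2,\ t&tv&v^3&\text{all others}\\ \hline
\ord X_f&-1&-1&0&0&1&\ge1\\
\wt X_f&-3&-2&0&1&2&\ge3
\end{array}
\end{equation}

In all three types let $B_k$ be the set of basis elements of weight at most $k$. Write $\ord B$ and $\wt B$ for the sums of the orders and of the weights of the elements of $B$. We choose a finite list $\mathcal B$ of sets $B_k$ with
\begin{equation}\label{balance}
\sum_{B\in\mathcal B}\ord B=\sum_{B\in\mathcal B}\wt B=0 .
\end{equation}
In types S and H, choose $k$ with $s=\ord B_k>0$, and take $n$ copies of $B_k$ and $s$ copies of $B_{-1}$. In type K put $s=\binom{2m+2}3\ge4m$. The pairs $(\ord,\wt)$ for $B_{-3}$, $B_1$, $B_2$ are
$$(-1,-3),\qquad(-2m-1,-2m-3),\qquad(s-2m-1,\,2s-2m-3),$$
and we take $(2m-1)s$, $s-4m$ and $4m$ copies of these sets, respectively.

Among the sets of basis elements of its own size, each $B\in\mathcal B$ has the least total order, and it is the only one with the least total weight. In type K this is read off from \eqref{weights}.

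\begin{lemma}\label{operator}
Suppose $\cP$ has type \textup S, \textup H or \textup K. There are $d\ge1$ and operators $c(y)$ on $\cP_F^{\otimes d}$, depending linearly on $y\in\cP_F^{\otimes d}$ (tensor products over $F$), with the following properties.
\begin{itemize}
\item[(a).] The operator $c(y)$ is given by a formula which involves only brackets and permutations of tensor factors. So the same formula defines an operator on $L^{\otimes d}$ for $y\in L^{\otimes d}$, compatibly with $j$.
\item[(b).] It preserves both filtrations. In particular it induces an endomorphism $C(y)$ of $T^{\otimes d}$, the quotient by the tensors of order greater than $-d$.
\item[(c).] On the graded space associated with $\wt$ it acts as $(\tr C(y))\,\Gamma$, where $\Gamma$ is independent of $y$ and is defined over $\C$.
\item[(d).] The formula $r(y)=\tr C(jy)$ defines a nonzero $\cP$-equivariant multilinear differential operator $\cP^{\otimes d}\to\cO$.
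\end{itemize}
\end{lemma}

\begin{proof}
Let $B=\{e_1,\dots,e_b\}\in\mathcal B$, and put $o_l=\ord e_l$ and $a=\sum_l(o_l+1)=b+\ord B$. For $y_1,\dots,y_b\in\cP_F$ define $c_B(y):\cP_F^{\otimes a}\to\cP_F^{\otimes b}$ by
$$\bigotimes_{l=1}^b\bigotimes_{i=0}^{o_l}\zeta_{l,i}\ \longmapsto\
\sum_{\gamma}\sgn(\gamma)\bigotimes_{l=1}^b\big(\ad\zeta_{l,0}\cdots\ad\zeta_{l,o_l}\big)(y_{\gamma(l)}),$$
where $\gamma$ runs over the permutations of $\{1,\dots,b\}$. When $o_l=-1$ the product of adjoint operators is empty. Let $c_0(y)$ be the tensor product of the $c_B$, $B\in\mathcal B$, with separate variables $y$ for each factor. By \eqref{balance} it is an endomorphism of $\cP_F^{\otimes d}$, where $d=\sum|B|$.

The map $c_B(y)$ depends only on $y_1\wedge\dots\wedge y_b$. This element has order at least $\ord B$, and modulo terms of weight greater than $\wt B$ it is a scalar multiple of $e_1\wedge\dots\wedge e_b$. So $c_0(y)$ preserves both filtrations. Let $y=e$ denote the substitution of the basis elements themselves. Then for some $\Delta(y)\in F$,
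\begin{equation}\label{leading}
c_0(y)-\Delta(y)c_0(e)\quad\text{strictly raises }\wt .
\end{equation}

Let $T_0=\C^n$, and let $\psi\in\End(T_0^{\otimes d})$ be induced by $c_0(e)$. In the formula for $c_B(e)$, the $l$-th factor vanishes at the origin if $o_{\gamma(l)}>o_l$. So only permutations preserving orders contribute to $\psi$. Regard the leading term $\bar e_l$ of $e_l$ as a symmetric $(o_l+1)$-linear map from $T_0$ to $T_0$. Up to a nonzero constant we obtain
$$\psi=\bigotimes_{B\in\mathcal B}\ \bigotimes_{o}\ \bigwedge_{e_l\in B,\ o_l=o}\bar e_l\ \ne\ 0 .$$

Let $G\subset GL(T_0)$ be $SL_n$ in type S and $Sp_{2m}$ in types H and K. The $\bar e_l$ in each exterior product span a $G$-stable subspace, and $G$ has no nontrivial characters. Hence $G$ fixes $\psi$. The centralizer of $G$ in $GL(T_0)$ is the torus generated by the one parameter groups defining $\ord$ and $\wt$. It fixes $\psi$ by \eqref{balance}.

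Now we use Luna's criterion \cite{Lu}: if a reductive group acts on an affine variety and a point is fixed by a reductive subgroup $G$, then its orbit is closed if and only if its orbit under the centralizer of $G$ is closed. So the $GL(T_0)$-orbit of $\psi$ is closed. It does not contain $0$, and therefore some homogeneous invariant polynomial of degree $k>0$ is nonzero at $\psi$. By the first fundamental theorem of invariant theory, $\tr(\varpi\psi^{\otimes k})\ne0$ for some permutation $\varpi$ of the tensor factors. Replacing $\mathcal B$ by $k$ copies of itself, we may assume that $\tr(\varpi\psi)\ne0$.

Put $c(y)=\varpi c_0(y)$. Then (a) and (b) hold. By \eqref{leading} we have $\tr C(y)=\Delta(y)\tr(\varpi\psi)$, which gives (c). The value of $r(e)$ at the origin is $\tr(\varpi\psi)\ne0$. Finally, for $\xi\in\cP$ and $y\in\cP^{\otimes d}$, the Lie derivative of $C(jy)$ along $\xi$ is $C(j(\xi\cdot y))$. Indeed both maps are $F$-linear, and by (a) they agree on the image of $\cP^{\otimes d}$. Taking traces proves (d).
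\end{proof}

\section{Differential operators with values in a dense subalgebra}

Let $R$ be a subalgebra of $\cO$. A linear map from $R$ to an $F$-vector space is a \emph{differential operator of order at most $k$} if all its $(k+1)$-fold commutators with multiplications by elements of $R$ vanish. The transcendence degree of $R$ may exceed $n$, so such an operator need not be expressible through $\p_1,\dots,\p_n$.

\begin{lemma}\label{exists}
Suppose $\cP$ has type \textup S, \textup H or \textup K, and let $R$ be the algebra generated by $U=r(L^{\otimes d})$. Then $R\ne\C$ is $L$-stable, and there is a nonzero differential operator $\Phi:R\to T$ with $\Phi(R)\subseteq L$.
\end{lemma}

\begin{proof}
The first assertion is Lemma~\ref{nonconst}. Let $\cA$ be the tensor algebra over $\C$ of the space $L^{\otimes d}$, with augmentation ideal $\fm$. Through $y\mapsto c(y)$ it acts on $L^{\otimes d}$ and, compatibly with $j$, on $\cP_F^{\otimes d}$. For $z\in\C$ define a homomorphism $\chi_z:\cA\to R$ by $\chi_z(y)=z\,r(y)$. It is surjective if $z\ne0$.

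\smallskip
{\bf Claim 1.} {\it If $z,z'\ne0$ and $\ker\chi_z=\ker\chi_{z'}$, then $z=z'$.}

The hypothesis gives an automorphism $\vartheta$ of $R$ which multiplies $U$ by $\kappa=z'/z$. Choose $f_1,\dots,f_n\in U$ as in Lemma~\ref{forms}(a), and use the $df_i$ as coordinates on $T$. The coordinates in $T^{\otimes d}$ of an element of $L^{\otimes d}$ are sums of products of $d$ elements of $U$, so $\vartheta$ multiplies them by $\kappa^d$. Choose a basis of $T^{\otimes d}$ in the image of $L^{\otimes d}$. For $y\in L^{\otimes d}$ the operator $C(jy)$ preserves this image. By Cramer's rule its matrix in that basis is fixed by $\vartheta$, and so is its trace $r(y)$. Thus $\kappa=1$.

\smallskip
Consider maps $\beta:L^{\otimes d}\to L$ given by a Lie monomial in which each of the $d$ arguments occurs once, and whose other entries are fixed elements of $L$. Applying $j$ to the fixed entries and taking the value at $u=0$, we get an $F$-linear map $\bar\beta:\cP_F^{\otimes d}\to T$ with $\bar\beta\circ j=\beta$.

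\smallskip
{\bf Claim 2.} {\it Every linear form on $T^{\otimes d}$, viewed as a form on $\cP_F^{\otimes d}$, is an $F$-linear combination of coordinates of maps $\bar\beta$.}

By \eqref{jets} we may allow the fixed entries to be arbitrary elements of $\cP_F$. It is then enough to prove the corresponding statement for $\cP$ over $\C$. The continuous dual $\cP^*$ is a simple $\cP$-module of countable dimension, so its endomorphisms are scalars. Hence $(\cP^*)^{\otimes d}$ is a simple module over the direct sum of $d$ copies of $\cP$. The coordinates at the origin of our Lie monomials span a submodule of it. This submodule is nonzero, because the $d$-fold commutators span a dense subspace of $\cP$. Claim 2 follows.

\smallskip
Choose finitely many $\beta$ that suffice in Claim 2. For $w>0$ large, all these $\bar\beta$ factor through the finite dimensional $F$-space
$$\cE=\cP_F^{\otimes d}/(\text{tensors of weight}\ge w).$$
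Put $e=\dim_F\cE$. By Lemma~\ref{operator}(c), $\cA$ acts on $\cE$ by triangular matrices whose diagonal characters have the form $\chi_z$. Some $C(jy)$, $y\in L^{\otimes d}$, has nonzero trace and so is not nilpotent. Hence there are $\tau\in L^{\otimes d}$ and one of the chosen $\beta$ such that the map
$$\phi:\cA\to L,\qquad\phi(a)=\beta(a\tau),$$
does not vanish on $\fm^e$.

We will replace $\phi$ by a \emph{translate} $a\mapsto\phi(b'ab)$, where $b,b'\in\cA$. Translates also take values in $L$. Let $\cA$ act on $\Hom_\C(\cA,T)$ by $(b\psi)(a)=\psi(ab)$. For a translate $\psi$, let $V_\psi$ be the $F$-span of $\cA\psi$. This module is a subquotient of $\cE$. Call $\psi$ \emph{essential} if $\psi(\fm^e)\ne0$. Equivalently, $\fm$ does not act nilpotently on $V_\psi$, and then $\psi(\fm^k)\ne0$ for all $k$. We may assume that $V=V_\phi$ has the least dimension among essential translates.

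\smallskip
{\bf Claim 3.} {\it There is $z\ne0$ such that $\ker\chi_z$ kills $V$ and every composition factor of $V$ has character $\chi_z$.}

Since $\phi(\fm^{2e})\ne0$, there are $b,b'\in\fm^e$ with $\phi(b'b)\ne0$. The translates $b\phi$ and $\phi'(a)=\phi(b'a)$ are both essential. By minimality $V_{b\phi}=V$, so $\fm V=V$. Also by minimality, the surjection $V\to V_{\phi'}$, $\psi\mapsto\psi(b'\,\cdot\,)$, is injective. Thus no nonzero element of $V$ vanishes on $\fm^e$.

Let $\chi_z$ be the character of a one dimensional quotient of $V$. Then $z\ne0$, because $\fm V=V$. If $a\in\ker\chi_z$, then $V_{a\phi}\ne V$. So $a\phi$ is not essential, and hence $a\phi=0$. This shows that $\ker\chi_z$ is the annihilator of $V$. In particular $\cA$ acts on $V$ by commuting operators. Therefore every character $\chi_{z'}$ occurring in $V$ occurs in a one dimensional quotient. The same argument gives $z'\ne0$ and $\ker\chi_{z'}=\ker\chi_z$, so $z'=z$ by Claim~1.

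\smallskip
By Claim 3 we can write $\phi=\Phi\circ\chi_z$ with a nonzero linear map $\Phi:R\to L$. Moreover $R$ acts on $V$ by triangular matrices, and all diagonal entries of the matrix of $f$ are equal to $f$. The map $\Phi$ sends $f$ to the value of $f\phi\in V$ at $1\in\cA$. A product of $e$ strictly triangular matrices on $V$ is zero, so $\Phi$ is a differential operator of order less than $e$.
\end{proof}

It remains to turn the unknown operator $\Phi$ into the standard operator $\delta$. We record slightly more, for use in the last section. Let $R$ be $L$-stable. Call a linear map $\Theta:R\to L$ \emph{decomposable} if
\begin{equation}\label{decomp}
\Theta(g_1g_2)=\sum_iu_i\cdot[\Phi_i(g_1),\Psi_i(g_2)]\qquad(g_1,g_2\in R)
\end{equation}
for finitely many linear maps $\Phi_i,\Psi_i:R\to L$ and elements $u_i$ of the enveloping algebra of $L$. If $\Theta$ is decomposable, then so are $g\mapsto\Theta(fg)$ for $f\in R$, and
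$$\xi\cdot\Theta=\ad\xi\circ\Theta-\Theta\circ\xi\qquad\text{for }\xi\in L.$$

\begin{lemma}\label{standard}
Let $R\ne\C$ be an $L$-stable subalgebra of $\cO$ with field of fractions $Q$. In type \textup W suppose that $RL\subseteq L$. In the other types suppose that there is a nonzero differential operator $\Phi:R\to T$ with $\Phi(R)\subseteq L$. Then there is $0\ne\nu\in N_Q$ such that $g\mapsto\delta(g\nu)$ is a decomposable map $R\to L$.
\end{lemma}

\begin{proof}
In type W choose $\xi\in L$ and $h\in R$ with $\xi(h)\ne0$, and use
$$2g_1g_2\,\xi(h)\xi=[g_1\xi,hg_2\xi]-[hg_1\xi,g_2\xi].$$

For the other types let $\Omega$ be the space of K\"ahler differentials of $Q$ over $\C$. The $k$-fold commutators of an operator $\Phi$ of order at most $k$ define a symmetric $k$-linear map on $\Omega$. The corresponding homogeneous polynomial map is the \emph{symbol} $s$, normalized so that for a formal variable $\lambda$ and $g,h\in R$,
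\begin{equation}\label{symbol}
e^{-\lambda h}\Phi(e^{\lambda h}g)=\lambda^kg\,s(dh)+\text{terms of lower degree in }\lambda .
\end{equation}
If the order is exactly $k$, then $s(dh)\ne0$ for some nonconstant $h\in R$. If $\Phi$ and $\Psi$ take values in $L$, then each coefficient of the series
\begin{equation}\label{series}
[\Phi(e^{\lambda h}g_1),\Psi(e^{-\lambda h}g_2)]
\end{equation}
has the form of the right side of \eqref{decomp}.

\smallskip
\noindent{\bf Case 1}: type S.

Let $\Phi$ have order $k$ and symbol $s$. Choose a nonconstant $h$ with $\sigma=s(dh)\ne0$. Note that $\sigma\in T_Q$. The symbols of the operators $R\to L$ of order at most $k$ form an $L$-stable $R$-module, so their $Q$-span is stable under $\fh_Q$.

An element $\tau=\sum a_i\otimes\xi_i$ of $\fh_Q$ acts on $\Omega$ by
$$\tau(df)=\sum a_i\,d(\xi_i(f))=-\sum\xi_i(f)\,da_i .$$
So $\tau$ kills the kernel of the restriction map $\Omega\to T_Q^*$. Let $\pi\ne0$ be the restriction of $dh$. If $\tau,\tau'\in\fh_Q$ both kill $\pi$, it follows that $\tau\tau'(dh)=\tau'\tau(dh)=0$. Hence
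$$([\tau,\tau']s)(dh)=[\tau,\tau']\sigma .$$
By Lemma~\ref{forms}(b), $\fh_Q$ maps onto $\mathfrak{sl}(T_Q)$. The annihilator of $\pi$ in $\mathfrak{sl}(T_Q)$ is $\mathfrak{sl}_{n-1}\ltimes Q^{n-1}$. As $n\ge3$, it is perfect and preserves no line in $T_Q$. So we can choose $\tau,\tau'$ with $[\tau,\tau']\sigma\notin Q\sigma$.

Clearing denominators, we obtain an operator $\Psi:R\to L$ of order $k$ whose symbol takes a value $\rho$ at $dh$ with $\sigma\wedge\rho\ne0$. We have $[\xi,\eta]=\delta(\xi\wedge\eta)$ for $\xi,\eta\in L$. By \eqref{symbol}, the coefficient of $\lambda^{2k}$ in \eqref{series} is therefore $(-1)^k\delta(g_1g_2\,\sigma\wedge\rho)$. Take $\nu=\sigma\wedge\rho$.

\smallskip
\noindent{\bf Case 2}: type H.

For a suitable $\xi\in L$ the differential operator $\Phi_0(g)=\omega(\xi,\Phi(g))$ from $R$ to $M_Q$ is nonzero, and $X_{\Phi_0(g)}=[\xi,\Phi(g)]\in L$. Let $k$ be its order, and let $\sigma\in M_Q$ be a nonzero value of its symbol at $dh$, with $h$ nonconstant. Use $g\mapsto X_{\Phi_0(g)}$ in both places of \eqref{series}. Since
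$$\{e^{\lambda h}A,e^{-\lambda h}B\}=\{A,B\}+\lambda X_h(AB),$$
the coefficient of $\lambda^{2k+1}$ is, up to sign, the field with Hamiltonian
$$X_h(g_1g_2\sigma^2)=\Div(g_1g_2\sigma^2X_h).$$
Take $\nu=\sigma^2X_h$. We have $\omega(\sigma X_h,T_Q)\subseteq M_Q$, so $\sigma X_h\in T_Q$ and $\nu\in N_Q$.

\smallskip
\noindent{\bf Case 3}: type K.

Let $\cN$ be the set of pairs $(Y,a)\in T\oplus F$ for which
\begin{equation}\label{first}
g\mapsto X_{\Div(gY)+ag}
\end{equation}
is a decomposable map $R\to L$. It is an $R$-submodule of $T\oplus F$. Apply the argument of Case 2 to $\Phi_0=\theta\circ\Phi$. This time
$$\{e^{\lambda h}A,e^{-\lambda h}B\}=\{A,B\}+\lambda\big(Z_{dh}(AB)-2h_tAB\big),$$
so $\cN$ contains a pair $(Y,a)$ with $Y=\sigma^2Z_{dh}$. Here $Y\ne0$, because a function killed by $\ker\theta$ is constant. We will show that $\cN$ contains a pair $(0,\nu)$ with $\nu\ne0$. This suffices, since then $\nu\in\theta(L)\subseteq N_Q$.

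Suppose that it does not. The commutator of $g\mapsto\Div(gY')+a'g$ with $f\in R$ is $Y'(f)$. So the first components of the elements of $\cN$ lie in the $Q$-form $M_QT_Q$ of $T$. By assumption they determine the second components. Hence there is an $F$-linear form $\ell$ on $T$ with $a'=\ell(Y')$ for all $(Y',a')\in\cN$.

Now let $X_f\in L$ act on the map \eqref{first}. Using $\Div[\xi,\eta]=\xi(\Div\eta)-\eta(\Div\xi)$ and $\Div X_f=(m+1)f_t$, we find that the result corresponds to the pair
$$\big([X_f,Y]-f_tY,\ \ X_f(a)-f_ta+(m+2)Y(f_t)\big).$$
Therefore
$$X_f(a)-f_ta+(m+2)Y(f_t)=\ell\big([X_f,Y]-f_tY\big).$$
After clearing denominators, density shows that this holds for all $f\in\cO$. Compare the second order symbols in $f$ and cancel the factor $\pi(Y)$. We get $(m+2)\pi(\p_t)=-\ell(Z_\pi)$ for all $\pi\in T^*$. For $\pi=\theta$ this says $m+2=0$, a contradiction.
\end{proof}

\begin{theorem}\label{dense}
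Let $L$ be a dense subalgebra of $W_n$, $S_n$, $H_n$ or $K_n$. There are an $L$-stable subalgebra $R\ne\C$ of $\cO$, with field of fractions $Q$, and an $L$-stable $R$-submodule $N'\subseteq N_Q$ with $QN'=N_Q$, such that $\delta(N')$ is a nonzero ideal of $L$.
\end{theorem}

\begin{proof}
Take $R$ from Lemma~\ref{typeW} or Lemma~\ref{exists}, and put $N'=\{\nu\in N_Q\mid\delta(R\nu)\subseteq L\}$. This $R$-module is nonzero by Lemma~\ref{standard}. It is $L$-stable because
\begin{equation}\label{equiv}
[\xi,\delta(g\nu)]=\delta(\xi(g)\nu)+\delta(g\,\xi\cdot\nu).
\end{equation}
Hence it spans $N_Q$ by Lemma~\ref{forms}(c), and its image is a nonzero ideal of $L$.
\end{proof}

\section{Classification of the simple Lie algebras}

A subalgebra $L_0$ of finite codimension in a Lie algebra $L$ defines the subalgebras
\begin{equation}\label{filtration}
L_{k+1}=\{\xi\in L_k\mid[\xi,L]\subseteq L_k\},\qquad k\ge0,
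\end{equation}
which all have finite codimension. We recall two classical results. The realization theorem \cite{GS} gives a homomorphism $L\to W_n$, $n=\dim L/L_0$, under which $L_0$ is the preimage of the fields vanishing at the origin. It is unique up to a formal change of coordinates. Suppose that $L$ is infinite dimensional and that $L_0$ is maximal and contains no nonzero ideal of $L$. Then this homomorphism is injective, and by Cartan's theorem \cite{Ca,GQS,Gu} the closure of its image is, in suitable coordinates, $W_n$, $S_n$, $H_n$, $K_n$, or the extension of $S_n$ or $H_n$ by the Euler field.

\begin{theorem}\label{main}
For an infinite dimensional Lie algebra $L$ the following are equivalent.
\begin{itemize}
\item[(a).] $L$ is simple and has a proper subalgebra of finite codimension.
\item[(b).] $L\simeq L(\cD)$ for a Cartan datum $\cD$.
\end{itemize}
Moreover, $L(\cD)=\delta(N)$ and $RL(\cD)=\cT$ for every embedded datum.
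\end{theorem}

\begin{proof}
(a)$\Rightarrow$(b). Choose a maximal subalgebra of finite codimension. The extensions by the Euler field have a nonzero continuous character, whereas $L$ is perfect. So $L$ is a dense subalgebra of one of the four algebras $\cP$. Let $R$ and $N'$ be as in Theorem~\ref{dense}. Evaluation at the origin is a point of $R$.

\smallskip
{\bf Claim 1.} {\it $R$ is $L$-simple.}

Let $J$ be a nonzero $L$-stable ideal of $R$. Then $\delta(J^3N')$ is a nonzero ideal of $L$, so it equals $L$. For $\nu\in N'$ and $f\in R$, the map $g\mapsto\delta(g\nu)(f)$ is a differential operator from $R$ to $R$ of order at most $2$. It therefore maps $J^3$ into $J$. So $J$ contains the nonzero $L$-stable ideal $J_0$ generated by all $\xi(f)$ with $\xi\in L$ and $f\in R$. Thus $J_0$ is the smallest nonzero $L$-stable ideal, and $J_0=J_0^2$.

We show that $J_0=R$ by the device in Levi's proof of the low power theorem \cite{Ri}; compare also \cite{Po}. Take $0\ne a\in J_0$. The ideal $J_0$ is generated by the elements $Da$, where $D$ runs over words in elements of $L$. So there is a finite expression
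$$a=\sum_ib_i\,(D_ia)(D_i'a),\qquad b_i\in R.$$
Let $\Sigma\subset L$ be the finite set of letters which occur, and let $k$ bound the sum of the lengths of $D_i$ and $D_i'$. Let $I$ be the ideal generated by the $Da$, where $D$ is a word in $\Sigma$ of length at most $k$. Apply such a $D$ to the expression above. Each resulting term contains two derivatives of $a$ of total length at most $2k$, and the shorter one lies in $I$. Hence $I=J_0I$. Since $I$ is a nonzero finitely generated ideal of a domain, Nakayama's lemma gives $J_0=R$.

\smallskip
{\bf Claim 2.} {\it $\cT=RL$ is a foliation, and the standard structure restricts to an embedded Cartan datum $\cD$ on it.}

The determinants $\Delta=\det(\xi_i(f_k))$, with $\xi_1,\dots,\xi_n\in L$ and $f_1,\dots,f_n\in R$, generate an $L$-stable ideal. It is nonzero by Lemma~\ref{forms}(a), so it is $R$. After inverting a nonzero $\Delta$, the map $\zeta\mapsto(\zeta(f_1),\dots,\zeta(f_n))$ identifies $\cT$ with the free module of rank $n$. So $\cT$ is a foliation of rank $n$, and $R$ is $\cT$-simple. Also $\cO\cT=W_n$ by density.

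In types S, H and K let $M$ be the $R$-module generated by the values of $\omega$ or $\theta$ on $\cT$. It is finitely generated, torsion free of rank one, and has a compatible action of $L$. The image of $\Hom_R(M,R)\otimes M\to R$ is a nonzero $L$-stable ideal, so $M$ is invertible. In types S and H, the action of $L$ on $M$ is its action on $\cO$. Hence $M$ is $\cT$-stable and is a flat line bundle, and $\omega$ is closed. In type K put $\cC=\cT\cap\ker\theta$. The maps $\cT\to\Hom_R(\cT,M)$ in type H and $\cC\to\Hom_R(\cC,M)$ in type K are $L$-equivariant and become bijective over $Q$. They are bijective by Lemma~\ref{compare}. Claim 2 follows.

\smallskip
By Lemma~\ref{compare} we have $N\subseteq N'$. Since $L\subseteq\cT\cap\cP$, Lemma~\ref{embed}(b) now gives
$$L=L^{(2)}\subseteq L(\cD)\subseteq\delta(N)\subseteq\delta(N')\subseteq L .$$

\smallskip
(b)$\Rightarrow$(a). Embed $\cD$ and put $L=L(\cD)$. By Lemma~\ref{embed}(b) it is dense in $\cP$. So it is infinite dimensional, and its elements vanishing at the origin form a subalgebra of codimension $n$. In type W, $\cT$ is simple by Jordan's theorem, and $L=\cT$.

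In the other types let $I$ be a nonzero ideal of $L$. It is dense, so $QI=QL=Q\cT$ by Lemma~\ref{forms}(b). Since $R\wL(\cD)=\cT$, the algebra $R$ is $\wL(\cD)$-simple. The module $RL$ is $\wL(\cD)$-stable, so $RL=\cT$ by Lemma~\ref{compare}. The same argument with $L$ in place of $\wL(\cD)$ gives $RI=\cT$. Thus $R$ is $I$-simple.

Take $0\ne\nu\in N$. For $\xi,\eta\in I$ the differential operator $g\mapsto[\xi,[\eta,\delta(g\nu)]]$ maps $R$ into $I$, because $L$ is an ideal of $\wL(\cD)$. It is nonzero for some $\xi,\eta$, since a dense subalgebra has zero centralizer in $\cP$. By Lemma~\ref{standard} applied to $I$, the $I$-stable module $\{\nu'\in N_Q\mid\delta(R\nu')\subseteq I\}$ is nonzero. It contains $N$ by Lemmas~\ref{forms}(c) and~\ref{compare}. Hence $L\subseteq\delta(N)\subseteq I$. This proves simplicity and the last assertion.
\end{proof}

\begin{corollary}
A simple Lie algebra of holomorphic vector fields on a complex manifold, or of formal vector fields in finitely many variables, is finite dimensional or isomorphic to some $L(\cD)$.
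\end{corollary}

\begin{proof}
The fields that vanish to a sufficiently high order at a suitable point form a proper subalgebra of finite codimension.
\end{proof}

The \emph{bracket width} of a simple Lie algebra is the least $s$ such that every element is a sum of $s$ brackets. It can be infinite, see \cite{AR}.

\begin{corollary}\label{width}
Let $L$ be a simple Lie algebra with a proper subalgebra of finite codimension. Then $L=[\xi_1,L]+\dots+[\xi_s,L]$ for some $\xi_1,\dots,\xi_s\in L$. In particular, $L$ has finite bracket width.
\end{corollary}

\begin{proof}
This is clear in finite dimension, so let $L=\delta(N)$ for an embedded datum. Let $\tau=\sum a_i\otimes\xi_i\in\fh_Q$ with $a_i\in R$. It acts on $T$ by $\eta\mapsto\sum\eta(a_i)\xi_i$, with trace $\tr\tau=\sum\xi_i(a_i)$. So
$$\sum_i\xi_i\cdot(a_i\nu)=\tau\nu+(\tr\tau)\nu\qquad(\nu\in N),$$
and the right side is $R$-linear in $\nu$. These endomorphisms of $N$ are not all zero, as can be checked on $\fg$. Indeed, in types S and H the trace vanishes and $\fg$ acts nontrivially. In types W and K there is an element of $\fg$ with positive integer eigenvalues on $T$.

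The sum of the images of these endomorphisms is a nonzero $L$-stable submodule of $N$. It equals $N$ by Lemmas~\ref{forms}(c) and~\ref{compare}. Since $N$ is finitely generated, finitely many $\tau$ suffice. Thus $N=\xi_1\cdot N+\dots+\xi_s\cdot N$ for some $\xi_i\in L$. Now apply $\delta$.
\end{proof}

\section{Isomorphisms and automorphisms of $L(\cD)$}

An isomorphism of Cartan data is an algebra isomorphism $R\to R'$ carrying $\cT$ to $\cT'$ and the structure to the structure. In types S and H this means that $\omega$ goes to $\omega'$ under an isomorphism of the flat line bundles. For a point $\varepsilon$ of $R$, let $L_\varepsilon$ be the subalgebra of $L=L(\cD)$ that preserves $\ker\varepsilon$. For type W the next theorem is in the line of \cite{Gr,S1}, and it includes the reduction of the isomorphism problem used in \cite{CGLZ}.

\begin{theorem}\label{iso}
Let $\cD$ and $\cD'$ be Cartan data, and let $L=L(\cD)$.
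\begin{itemize}
\item[(a).] The maximal subalgebras of finite codimension in $L$ are exactly the $L_\varepsilon$.
\item[(b).] Every isomorphism $L(\cD)\to L(\cD')$ is induced by an isomorphism $\cD\to\cD'$. In particular, every automorphism of $L$ is induced by an automorphism of $\cD$.
\end{itemize}
\end{theorem}

\begin{proof}
(a). Each $L_\varepsilon$ is maximal, by Lemma~\ref{embed} and the corresponding property of $\cP$. Conversely, embed $\cD$, let $L_0$ be a maximal subalgebra of finite codimension, and define $L_k$ by \eqref{filtration}. Let $N''$ be the set of $\nu\in N_Q$ such that for each $k$ there is an ideal $\fa\subseteq R$ of finite codimension with $\delta(\fa\nu)\subseteq L_k$. This is an $R$-module. It is $L$-stable by \eqref{equiv}, since $\{g\in\fa\mid\xi(g)\in\fa\}$ is again an ideal of finite codimension.

By Lemma~\ref{standard} there is $\nu\ne0$ such that $\Theta(g)=\delta(g\nu)$ satisfies \eqref{decomp}. Let $l$ bound the degrees of the $u_i$. The elements $g_1$ with $\Phi_i(g_1)\in L_{k+l+1}$ for all $i$ form a subspace of finite codimension in $R$, and $\Theta$ maps the ideal they generate into $L_k$. So $\nu\in N''$. Lemmas~\ref{forms}(c) and~\ref{compare} give $N\subseteq N''$.

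Since $N$ is finitely generated, the ideal $\fa=\{g\in R\mid\delta(gN)\subseteq L_0\}$ has finite codimension. It is proper because $\delta(N)=L$, and it is $L_0$-stable by \eqref{equiv}. A derivation of the finite dimensional algebra $R/\fa$ preserves all its maximal ideals. Hence $L_0\subseteq L_\varepsilon$ for some point $\varepsilon$, and equality holds by maximality.

(b). Identify $L(\cD')$ with $L$ through the given isomorphism, and choose a point $\varepsilon'$ of $R'$. By (a), $L_{\varepsilon'}=L_\varepsilon$ for a point $\varepsilon$ of $R$. Embed the two data at these points. By uniqueness in the realization theorem, we may assume that the two embeddings of $L$ in $W_n$ coincide. The closure of $L$ determines the type, the form $\omega$ up to a constant factor, and the contact distribution. Also $\cT=RL$ and $\cT'=R'L$. So it is enough to prove that $R=R'$ inside $\cO$.

Consider the functions $r(y)$, with $y$ in $L$, from Lemma~\ref{operator} or from the proof of Lemma~\ref{typeW}. Each is the trace of an endomorphism of a tensor power of $T$ which preserves the image of the same tensor power of $L$. That endomorphism preserves the corresponding tensor powers of the projective modules $\cT$ and $\cT'$, so $r(y)\in R\cap R'$. By Lemmas~\ref{nonconst} and~\ref{forms}(a), there are $f_1,\dots,f_n\in R\cap R'$ with independent differentials.

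Take $0\ne\nu\in N$. For some $i$ the differential operator $g\mapsto\delta(g\nu)(f_i)$ is nonzero. It maps $R$ into $R'$, because $\delta(R\nu)\subseteq L$ and $R'$ is $L$-stable. Its iterated commutators with $f_1,\dots,f_n$ have the same property, and one of them is multiplication by a nonzero element. So $\{b\in R'\mid bR\subseteq R'\}$ is a nonzero ideal of $R'$. It is $L$-stable, hence contains $1$. Thus $R\subseteq R'$, and by symmetry $R=R'$.
\end{proof}

\end{document}
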